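\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{rem}{\paragraph{Remark}}{\qed\vspace{1em}}
\newenvironment{dem}{\paragraph{Proof}}{\qed\vspace{1em}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zp}{\Z_p}
\newcommand{\Qp}{\Q_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fil}{\mathrm{F}^{+}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rad}{rad}
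\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Fitt}{Fitt}

\title{Non-vanishing of $p$-adic Heights for Ring Class Twists of
Ordinary Galois Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

We prove a non-vanishing theorem for cyclotomic $p$-adic heights in
every dimension. Let $W$ be an absolutely irreducible, ordinary,
conjugate-symplectic Galois representation of weight $-1$ and of odd
Selmer rank. Then $W$ has infinitely many twists by ring class
characters of $p$-power order whose Selmer group is a line of non-zero
height. There is no hypothesis on the residual representation, and $p$
is any odd prime. We deduce that, for an ordinary Hilbert new form of
parallel weight $2$ without complex multiplication, over any totally
real field, both sides of the $p$-adic Gross-Zagier formula are
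non-zero for infinitely many ring class characters.

In the cohomological part, we view the height as the obstruction to a
first order deformation. Auxiliary primes turn this obstruction into a
skew-Hermitian matrix over the dual numbers. We have no control on its
diagonal blocks, but we can prescribe the other blocks, and this is
enough. In the geometric part, a norm relation shows that Heegner
points survive in the resulting twists.

\section*{R\'esum\'e}

Nous montrons qu'une repr\'esentation galoisienne absolument
irr\'eductible, ordinaire, conjugu\'ee-symplectique, de poids $-1$ et
de rang de Selmer impair admet une infinit\'e de tordues
anticyclotomiques dont le groupe de Selmer est une droite de hauteur
$p$-adique non nulle. Pour une forme de Hilbert ordinaire de poids
parall\`ele $2$ sans multiplication complexe, les deux membres de la
formule de Gross-Zagier $p$-adique sont non nuls pour une infinit\'e
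de caract\`eres.

\tableofcontents

\section{Introduction}

Perrin-Riou \cite{PR} found a $p$-adic counterpart of the formula of
Gross and Zagier \cite{GZ}: the cyclotomic derivative of a $p$-adic
$L$ function is the $p$-adic height of a Heegner point. Nekov\'a\v{r}
\cite{Nek95} treated higher weights. Ma \cite{Ma} and Disegni
\cite{Dis15} treated totally real fields, using the work of Zhang
\cite{Zhang}, and Disegni \cite{Dis17} then allowed twists by
characters. There are now formulas of this kind for unitary groups of
higher rank \cite{DL}.

None of these formulas tells us whether its two sides are non-zero. A
$p$-adic height has no positivity, and its non-degeneracy is a
conjecture of Schneider \cite{Sch}. This conjecture is what is needed
to pass from a simple zero of a complex $L$ function to a simple zero
of the $p$-adic one.

The general results in the literature are of two kinds. With complex
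multiplication, there is Bertrand's theorem for elliptic curves
\cite{Ber}, and Burungale and Disegni \cite{BD} proved non-vanishing
for almost all anticyclotomic twists of CM abelian varieties. At
non-ordinary primes there are two natural heights, and by comparing
them one shows in many cases that one of them is non-trivial; see
Kobayashi \cite{Kob} and Adachi, Katagiri and Shii \cite{AKS}. Neither
method reaches the canonical height of an ordinary motive without
complex multiplication. We treat such motives here, in any dimension,
allowing a twist as in \cite{BD}.

Let $p$ be an odd prime. Let $E/F$ be a quadratic extension of number
fields in which some real place of $F$ becomes complex, for instance a
CM extension. Let $c\in G_F\smallsetminus G_E$ be a complex
conjugation at that place, and $\xi$ the $p$-adic cyclotomic
character. Let $W$ be a continuous representation of $G_E$, of
dimension $d$ over a finite extension $L$ of $\Qp$, unramified at
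almost all places. We assume:
\begin{itemize}
\item[(W1)] $W$ is absolutely irreducible and has a non-degenerate
symmetric pairing such that
$(\sigma x,c\sigma c\,y)=\xi(\sigma)(x,y)$ for $\sigma\in G_E$;
\item[(W2)] $W$ is potentially crystalline above $p$, and its
Weil-Deligne representation at each finite place is pure of weight
$-1$;
\item[(W3)] at each place above $p$, $W$ has a local subrepresentation
with Hodge-Tate weights $>0$ whose quotient has Hodge-Tate weights
$\leq0$.
\end{itemize}
Condition (W3) is Panchishkin's form of ordinarity. Among the examples
are Tate modules of ordinary abelian varieties $A/F$ with
$\End_E(A)=\Z$, and the self-dual twists of the odd symmetric powers
of an ordinary elliptic curve over $F$ without complex multiplication.

The three conditions are preserved when $W$ is twisted by a ring class
character $\chi$ of $E/F$. The dual $(W\otimes\chi)^*(1)$ is the
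conjugate of $W\otimes\chi$ by $c$. Hence the canonical cyclotomic
height of Nekov\'a\v{r} \cite{Nek93,Nek06} is a bilinear form on the
Bloch-Kato Selmer group $H^1_f(E,W\otimes\chi)$. Our main result is
the following.

\begin{thm}\label{main}
Suppose that $\dim H^1_f(E,W)$ is odd, or that $d$ is odd. Then there
are infinitely many ring class characters $\chi$ of $p$-power order
such that
$$
\dim H^1_f(E,W\otimes\chi)=1
$$
and the cyclotomic $p$-adic height is non-zero on this line. They can
be chosen to be locally trivial at any given finite set of places.
\end{thm}

For Hilbert modular forms we can also arrange that the line is spanned
by a Heegner point. Let $F$ be totally real and $E$ totally imaginary,
with quadratic character $\eta$ and relative discriminant $D$. Let $f$
be a new form over $F$ of parallel weight $2$, level $N$ and trivial
central character, without complex multiplication. Assume that $N$,
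$D$ and $p$ are pairwise coprime, that $f$ is ordinary at all primes
above $p$, and that $\eta(N)=(-1)^{[F:\Q]-1}$. Let $L_p$ be the
$p$-adic $L$ function of $f$ over $E$, and $\xi_E$ the restriction of
$\xi$ to $G_E$.

\begin{thm}\label{heegner}
There are infinitely many ring class characters $\chi$ such that:
\begin{enumerate}
\item $L(s,f,\chi)$ has a simple zero at $s=1$, and a Heegner point
attached to $(f,\chi)$ has non-zero cyclotomic $p$-adic height;
\item if the primes above $p$ split in $E$, then $L_p(\chi)=0$ and the
cyclotomic derivative $L'_{p,\xi_E}(\chi)$ is non-zero.
\end{enumerate}
If $\chi_0$ is any ring class character of conductor prime to $N$ with
$L'(1,f,\chi_0)\neq0$, we may take $\chi\chi_0^{-1}$ of $p$-power
order.
\end{thm}

\begin{rem}
Mazur and Rubin \cite{MR02} conjectured that heights of Heegner points
are generically non-zero in the anticyclotomic $\Zp$-tower; see also
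Howard \cite{How}. Theorem \ref{heegner} gives this non-vanishing on
the branch through each of its characters $\chi$. We do not prove it
on a branch given in advance, and we do not prove Schneider's
conjecture for $W$ itself. Our characters are ramified at auxiliary
primes, and we have no bound for their order.
\end{rem}

Here is the idea of the proof. A Selmer class has height zero when it
lifts to the first order cyclotomic deformation of $W$. After a twist
ramified at Kolyvagin primes $\q_1,\dots,\q_j$, the deformed Selmer
group is controlled by a skew-Hermitian matrix over $L[\eps]$, with
one block for each pair of primes. The diagonal block at $\q_i$ is the
value at the Frobenius of $\q_i$ of classes which themselves depend on
$\q_i$, and the Chebotarev theorem says nothing about it. The other
blocks can be prescribed, including their $\eps$-parts, because the
cyclotomic deformation is a non-split extension. A quadratic form with
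an adjustable cross term can be made non-zero whatever its diagonal
terms are.

\begin{rem}
The transverse local condition and the parity argument are those of
Mazur and Rubin \cite{MR07}. We use Sweeting's ultraprimes \cite{Swe}
in order to work in characteristic zero. The use of several primes to
get around an uncontrolled diagonal term goes back to Khare, Larsen
and Ramakrishna \cite{KLR}, in the deformation theory of Galois
representations. Kriz and Nordentoft \cite{KN} used tame $p$-power
towers as a substitute for $\Zp$-extensions to study complex $L$
values.
\end{rem}

We give one application. Let $A/F$ be an abelian variety with good
ordinary reduction above $p$, such that $\End_E(A)=\Z$ and the
$p^\infty$-Selmer group of $A/E$ has odd corank. Here $E/F$ is as in
Theorem \ref{main}.

\begin{cor}
There are infinitely many cyclic extensions $M/E$, dihedral over $F$
and of degree $p^m>1$ for some $m$, with the following property. The
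part of $H^1_f(M,V_pA)$ on which $\Gal(M/E)$ acts by faithful
characters has dimension $p^m-p^{m-1}$, and the cyclotomic height is
non-degenerate on it.
\end{cor}

\begin{dem}
By Faltings' theorem $V_pA$ is absolutely irreducible over $E$. If
$e$ is the Weil pairing of a polarization, then $(x,y)=e(x,cy)$
satisfies (W1). Let $M$ be the field cut out by a non-trivial
character given by Theorem \ref{main}. The faithful characters of
$\Gal(M/E)$ are its conjugates over $\Qp$, so each of them contributes
a line of non-zero height.
\end{dem}

\paragraph{Notations and conventions}
We fix embeddings of $\overline{\Q}$ into $\C$ and $\overline{\Qp}$,
and write:\\
$G_k$: the absolute Galois group of a field $k$;\\
$G_{k,S}$: the Galois group of the maximal extension unramified
outside $S$;\\
$\OO$, $\varpi$: the ring of integers of $L$ and a uniformiser;\\
$l=\log_p\circ\,\xi$: the cyclotomic logarithm;\\
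$R$: either $L$ or $L[\eps]$, where $\eps^2=0$;\\
$a\mapsto\bar a$: the $L$-linear involution of $R$ with
$\bar\eps=-\eps$.

Frobenius elements are arithmetic, and $\xi$ has Hodge-Tate weight
$1$. The dimension of an $R$-module is its dimension over $L$. The
ring $R$ is self-injective, so a free submodule of an $R$-module is a
direct summand. Sesquilinear forms are linear in the first variable.
Such a form $A$ is \textbf{skew-Hermitian} if
$A(y,x)=-\overline{A(x,y)}$. We write $\rad A$ for its radical and
$A_0$ for its reduction modulo $\eps$, which is an alternating form
over $L$. If $R=L$, then $A_0=A$.

\newpage

\centerline{\Large{Part I. Cohomological part}}

\section{Selmer groups and heights}

\subsection{The induced representation}

Put $V=\Ind_{G_E}^{G_F}W=W\oplus cW$. Let $e$ be the alternating form
on $V$ for which $W$ and $cW$ are isotropic and $e(x,cy)=(x,y)$ for
$x,y\in W$. By (W1), we have $e(\sigma x,\sigma y)=\xi(\sigma)e(x,y)$
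for all $\sigma\in G_F$. The eigenspaces $V^+$ and $V^-$ of $c$ are
therefore isotropic, of dimension $d$, and dual to each other.

Put $W_R=W\otimes R$ and $V_R=V\otimes R$, where for $R=L[\eps]$ we
multiply the Galois action by the character $1+\eps l$. In that case
we also write $W_\eps$ and $V_\eps$. The sesquilinear extension of $e$
to $V_R$ is skew-Hermitian and still has multiplier $\xi$. The
eigenspaces of $c$ are $V_R^\pm=V^\pm\otimes R$.

After enlarging $L$, we may fix a self-dual $G_E$-stable lattice
$T_W\subset W$. Indeed, let $T'$ be maximal among the stable lattices
contained in their dual. Then $\varpi T'^\vee\subset T'$, and
$T'+\sqrt\varpi\,T'^\vee$ is self-dual over $L(\sqrt\varpi)$. Put
$T=\Ind T_W$.

\subsection{The height as an obstruction}

Fix a finite set $S$ of places of $F$. We require that it contain the
infinite places, the places above $p$ and the places where $V$ is
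ramified, and that the ring $\OO_{E,S}$ of $S$-integers of $E$ be
principal. It may be taken as large as we wish.

If $v\nmid p$ is finite, purity gives $H^0(F_v,V)=0$. By local duality
and the Euler characteristic formula, all the groups $H^i(F_v,V_R)$
vanish. If $v\mid p$, let $\Fil_vV$ be the largest local
subrepresentation with positive Hodge-Tate weights. By (W3) it is its
own orthogonal complement, and by (W2) we have
$H^0(F_v,V/\Fil_vV)=0$. We say that a class is \textbf{ordinary} if
its image in $H^1(F_v,V_R/\Fil_vV_R)$ is zero for all $v\mid p$. This
local condition is its own annihilator under local duality.

Let $\Sel(V_R)$ be the module of ordinary classes in
$H^1(G_{F,S},V_R)$. By Shapiro's lemma it is equal to the module
$\Sel(W_R)$ defined in the same way over $E$.

\begin{lem}\label{criterion}
We have $\Sel(W)=H^1_f(E,W)$. If $\Sel(W)\neq0$ and
$\dim\Sel(W_\eps)\leq1$, then $\Sel(W)$ is a line on which the height
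is non-zero.
\end{lem}

\begin{dem}
Under (W2) and (W3) the ordinary condition is the condition of Bloch
and Kato \cite[\S6]{Nek93}. By the local vanishing above, $\Sel(W_R)$
is the group $\widetilde H^1_f(W_R)$ of the Selmer complex. Up to
sign, the height is the connecting map $\beta$ in the exact sequence
$$
0\rightarrow\Sel(W)\xrightarrow{\eps}\Sel(W_\eps)\rightarrow\Sel(W)
\xrightarrow{\beta}\widetilde H^2_f(W)\simeq H^1_f(E,W^*(1))^*;
$$
see \cite[\S11.1]{Nek06}, and \cite[\S\S11.3--11.4]{Nek06} for the
comparison with the other definitions. Our hypotheses force the first
map to be an isomorphism of lines. Hence $\beta$ is injective.
\end{dem}

\subsection{The field of coefficients}

\begin{lem}\label{field}
Suppose that $V$ is absolutely irreducible and that $\dim\Sel(V)$ is
odd. Then $V$, a multiple of $e$ and the spaces $\Fil_vV$ descend to a
representation $V'$ over a subfield $L'\subset L$ such that
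$\Qp[G_F]\rightarrow\End_{L'}(V')$ is surjective.
\end{lem}

\begin{dem}
Let $\mathcal A$ be the image of $\Qp[G_F]$ in $\End_L(V)$. Every
non-zero ideal of $\mathcal A$ spans $\End_L(V)$ over $L$. So
$\mathcal A$ is simple, its centre $L'$ lies in $L$, and
$\mathcal A\otimes_{L'}L=\End_L(V)$. The adjoint involution
$\sigma\mapsto\xi(\sigma)\sigma^{-1}$ preserves $\mathcal A$ and fixes
$L'$. Since $L'$ is a local field, the index $i$ of $\mathcal A$ is
$1$ or $2$.

Let $V'$ be the simple $\mathcal A$-module, so that
$V'\otimes_{L'}L\simeq V^{\oplus i}$. The group $H^1_f(F,V')$ is a
vector space over a division algebra of dimension $i^2$ over $L'$.
Hence $i$ divides $\dim H^1_f(F,V)$, and $i=1$. The form $e$ is unique
up to a scalar and $\Fil_v$ is an additive functor, so both descend.
\end{dem}

\section{Ring class characters}

\subsection{Kolyvagin primes}

Let $E_m$ be the extension of $E$ generated by all $p^m$-th roots of
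the elements of $\OO_{E,S}^\times$, and let $E_\infty=\bigcup E_m$.
These fields are Galois over $F$, and $\mu_{p^m}\subset E_m$. A
\textbf{Kolyvagin prime of depth $m\geq1$} is a prime $q\notin S$ of
$F$, together with a Frobenius element $\phi_q\in G_F$ which agrees
with $c$ on $E_m$ and on $T/pT$. Such a prime is inert in $E$, and
$\Nm q\equiv-1\bmod p^m$. Let $\tau_q$ be a generator of tame inertia
in the same decomposition group.

\begin{lem}\label{character}
There is a homomorphism $\psi_q:G_E\rightarrow\Z/p^m$ which is
unramified outside $q$, surjective on inertia at $q$, and zero on the
decomposition groups above $S$. It satisfies
$\psi_q(c\sigma c)=-\psi_q(\sigma)$, and $\psi_q(g^2)=0$ for every
$g\in G_F\smallsetminus G_E$.
\end{lem}

\begin{dem}
Let $k$ be the residue field of $E$ at $q$. As $\OO_{E,S}$ is
principal, the maximal abelian extension of $E$ of conductor dividing
$q$ in which $S$ splits has Galois group $k^\times/\OO_{E,S}^\times$.
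Since $\phi_q^2$ is trivial on $E_m$, the $S$-units are $p^m$-th
powers in $k$, and this group has a cyclic quotient of order $p^m$.
Conjugation acts on the quotient by $\Nm q\equiv-1$. Finally,
conjugation by $g$ fixes $g^2$ and negates $\psi_q$, and $p$ is odd.
\end{dem}

For a finite set $Q$ of Kolyvagin primes of depth $m$, put
$\psi_Q=\sum_{q\in Q}\psi_q$. For $\zeta\in\mu_{p^m}$ the character
$\zeta^{\psi_Q}$ is trivial on the id\`eles of $F$, so it is a ring
class character.

\subsection{Parity}

\begin{lem}\label{parity}
If $\chi=\zeta^{\psi_Q}$ with $\zeta\neq1$, then
$$
\dim\Sel(W\otimes\chi)\equiv\dim\Sel(W)+d\cdot\#Q\pmod2.
$$
\end{lem}

\begin{dem}
We follow \cite{MR07} and \cite{Nek15}. We may assume $\zeta\in L$.
The self-dual lattices $T$ and $T_\chi=\Ind(T_W\otimes\chi)$ have the
same reduction $\overline T$ modulo $\varpi$. The images of
$H^1_f(F_v,T)$ and $H^1_f(F_v,T_\chi)$ are maximal isotropic subspaces
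$\mathcal F_v$ and $\mathcal F'_v$ of the quadratic space
$H^1(F_v,\overline T)$. Flach's pairing \cite{Fla} on the Selmer group
of $V/T$ modulo its divisible part is perfect and alternating. Hence
$$
\dim\Sel(W)\equiv\dim H^1_{\mathcal F}(F,\overline T)
-\dim H^0(F,\overline T)\pmod2,
$$
where the dimensions on the right are over $\OO/\varpi$. The same
holds for $W\otimes\chi$ and $\mathcal F'$.

The global classes form a maximal isotropic subspace of
$\bigoplus_{v\in S\cup Q}H^1(F_v,\overline T)$. For maximal isotropic
subspaces of a quadratic space, the codimension of the intersection is
additive modulo $2$. So the two Selmer ranks differ modulo $2$ by
$\sum_v\dim\mathcal F_v/(\mathcal F_v\cap\mathcal F'_v)$.

The terms with $v\in S$ are zero, because $\chi$ is locally trivial
there. Let $q\in Q$, and identify $H^1(F_q,\overline T)$ with
$\Hom(G_{E_q},T_W/\varpi)$. Then $\mathcal F_q$ is the unramified
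subspace, of dimension $d$. Let $x$ be a cocycle of $G_{E_q}$ with
values in $T_W\otimes\chi$. Evaluating it on the tame relation
$\phi_q^2\tau_q\phi_q^{-2}=\tau_q^{(\Nm q)^2}$ gives
$$
(\chi(\tau_q)-1)\,x(\phi_q^2)=(\phi_q^2-1)\,x(\tau_q)\in pT_W.
$$
As $p$ is odd, this implies $x(\phi_q^2)\in\varpi T_W$. Thus
$\mathcal F_q\cap\mathcal F'_q=0$, and $q$ contributes $d$.
\end{dem}

\section{Ultraprimes}

\subsection{Definition and cohomology}

Fix a non-principal ultrafilter $\mathcal U$ on the positive integers.
``For almost all $n$'' will mean for all $n$ in a member of
$\mathcal U$. Let $K_m$ be the compositum of $E_m$ and the field cut
out by $T/p^mT$, and let $K_\infty=\bigcup K_m$.

Fix also an element $h\in G_{E_\infty}$ which acts trivially on
$T/pT$. For Theorem \ref{main} one can take $h=1$; another choice will
be needed in Part II. An \textbf{ultraprime} $\q$ is a sequence of
primes $q_n\notin S$, with Frobenius elements such that
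\begin{equation}\label{frob}
\phi_{q_n}=c\,h^{p^n}\quad\textrm{on }K_{n^2}.
\end{equation}
Then $q_n$ is a Kolyvagin prime of depth $n^2$, and the action of
$\phi_{q_n}$ on $V_R$ tends to that of $c$. In a set $Q$ of
ultraprimes we always require that the $n$-th members be distinct
primes for almost all $n$. They form a set $Q_n$.

Let $Q$ be finite and let $M$ be a finite $p$-primary
$G_{F,S}$-module. The groups $H^i(G_{F,S\cup Q_n},M)$ have bounded
order, since $\#Q_n$ is bounded. Their ultraproduct $H^i_Q(M)$ is
therefore finite. For a stable lattice $T_R\subset V_R$, put
$$
H^i_Q(T_R)=\varprojlim_kH^i_Q(T_R/p^k),\qquad
H^i_Q(V_R)=H^i_Q(T_R)\otimes\Q.
$$
Ultraproducts and inverse limits of finite groups are exact. So these
groups have the usual long exact sequences, $H^i_Q(T_R)$ is finitely
generated over $\Zp$, and $H^i_Q(V_R)$ does not depend on the lattice.
For $Q=\emptyset$ we recover $H^i(G_{F,S},V_R)$.

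Let $\q$ be an ultraprime, in $Q$ or disjoint from it. Evaluating
cocycles at $\phi_{q_n}^2$ and at $\tau_{q_n}$, and passing to the
limit, gives $R$-linear maps
$$
f_\q:H^1_Q(V_R)\rightarrow V_R^+,\qquad
s_\q:H^1_Q(V_R)\rightarrow V_R^-.
$$
Indeed, let $M=T_R/p^k$ and let $n$ be large. Then $H^1(F_{q_n},M)$ is
the group of $\phi_{q_n}$-equivariant homomorphisms
$G_{E_{q_n}}\rightarrow M$. Such a homomorphism factors through the
group $(\Z/p^k)^2$ generated by $\phi_{q_n}^2$ and $\tau_{q_n}$, and
$\phi_{q_n}$ acts on these generators by $+1$ and $-1$. Thus the local
cohomology at $\q$ is $V_R^+\oplus V_R^-$. A class of
$H^1_{Q\cup\{\q\}}(V_R)$ lies in $H^1_Q(V_R)$ if and only if $s_\q$
kills it.

\subsection{Duality}

For disjoint finite sets $Q$ and $P$ of ultraprimes, put
$$
\Sel_Q^P(V_R)=\{x\in H^1_{Q\cup P}(V_R):\ x\textrm{ is ordinary, and }
f_\q(x)=0\textrm{ for }\q\in Q\}.
$$
We omit $P$ when it is empty. Since $H^0(F,V)$ and the groups
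$H^0(F_v,V/\Fil_vV)$ vanish, there is an exact sequence
\begin{equation}\label{epsseq}
0\rightarrow\Sel_Q(V)\xrightarrow{\eps}\Sel_Q(V_\eps)
\rightarrow\Sel_Q(V).
\end{equation}

By the formula for the tame symbol, the local Tate pairing at $\q$ is
$$
\langle x,y\rangle_\q=e(f_\q x,s_\q y)-e(s_\q x,f_\q y),
$$
up to a factor in $\Zp^\times$ which we absorb into $s_\q$.

\begin{lem}\label{duality}
\begin{enumerate}
\item We have $\sum_{\q\in P}\langle x,y\rangle_\q=0$ for
$x,y\in\Sel_Q^P(V_R)$.
\item The map $(s_\q)_{\q\in P}$ identifies
$\Sel_Q^P(V_R)/\Sel_Q(V_R)$ with the annihilator in $(V_R^-)^P$ of the
image of $(f_\q)_{\q\in P}:\Sel_Q(V_R)\rightarrow(V_R^+)^P$.
\end{enumerate}
\end{lem}

\begin{dem}
Take the Poitou-Tate sequence for $T_R/p^k$ and $S\cup Q_n\cup P_n$,
form the ultraproduct and the limit over $k$, and invert $p$. We find
that the image of $H^1_{Q\cup P}(V_R)$ in
$$
\bigoplus_{v\mid p}H^1(F_v,V_R)\oplus(V_R^+\oplus V_R^-)^{Q\cup P}
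$$
is its own annihilator. The conditions imposed at $p$ and at $Q$ are
their own annihilators as well. Hence the image of $\Sel_Q^P(V_R)$ in
$(V_R^+\oplus V_R^-)^P$ is its own annihilator. Its intersection with
$(V_R^+)^P$ is the image of $\Sel_Q(V_R)$, and both assertions follow.
\end{dem}

\subsection{The Chebotarev theorem}

From here to the end of section \ref{choice} we assume:
\begin{equation}\label{full}
\Qp[G_F]\rightarrow\End_L(V)\textrm{ is surjective.}
\end{equation}

\begin{lem}\label{algebra}
The map $\Qp[G_F]\rightarrow\End_R(V_R)$ is surjective.
\end{lem}

\begin{dem}
Let $R=L[\eps]$, and let $\mathcal A$ be the image. Its intersection
with $\eps\End_L(V)$ is a bimodule over $\End_L(V)$, so it is zero or
everything. If it were zero, $\mathcal A$ would be simple and $V_\eps$
would be a semisimple $L[G_F]$-module. But the class of the extension
$0\rightarrow V\rightarrow V_\eps\rightarrow V\rightarrow0$ in
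$H^1(F,\End V)$ has trace $2d\cdot l\neq0$.
\end{dem}

\begin{lem}\label{inflation}
The groups $H^1(\Gal(K_\infty/F),T_R/p^k)$ are killed by a power of
$p$ which does not depend on $k$.
\end{lem}

\begin{dem}
Let $\mathcal G$ be the image of $G_F$ in $\mathrm{GL}(V)$. The field
it cuts out contains $E(\mu_{p^\infty})$. So the kernel $\mathcal K$
of $\Gal(K_\infty/F)\rightarrow\mathcal G$ is a finitely generated
$\Zp$-module on which $G_E$ acts by $\xi$. The subspace of $V$ on
which $G_E$ acts by $\xi$ is $G_F$-stable and isotropic, hence zero.
Thus $\Hom_{G_F}(\mathcal K,V_R)=0$, and
$\Hom_{G_F}(\mathcal K,V_R/T_R)$ is finite. By inflation and
restriction it remains to treat $H^1(\mathcal G,T_R/p^k)$.

The Lie algebra of $\mathcal G$ is reductive, because $V$ is
semisimple. The trace is non-zero on it, because $\det V=\xi^d$. So it
has a central element of non-zero trace. The exponential $z$ of a
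small non-zero multiple of this element lies in $\mathcal G$, has
finitely many conjugates, and satisfies $\tr z\neq2d$. Let $\theta$ be
the sum of $z'-1$ over the conjugates $z'$ of $z$. It is central in
$\Z[\mathcal G]$ and has augmentation zero, so it acts by zero on
cohomology. On $V$ it acts by a scalar, which is non-zero since its
trace is. Hence $\theta$ is invertible on $V_R$, and it divides a
power of $p$ in $\End_{\mathcal G}(T_R)$.
\end{dem}

\begin{prop}\label{chebotarev}
Let $Q$ be a finite set of ultraprimes, $Y$ an $R$-submodule of
$H^1_Q(V_R)$, and $B:Y\rightarrow V_R^+$ an $R$-linear map. There are
an ultraprime $\q$ disjoint from $Q$ and an integer $t\neq0$ such that
$f_\q|_Y=tB$.
\end{prop}

\begin{dem}
Put $\Omega=\prod_nG_{K_{n^2}}$. Evaluating cocycles at
$\sigma=(\sigma_n)$ gives a $G_F$-equivariant homomorphism
$\Omega\rightarrow\Hom_R(Y,V_R)$. Its image $J$ is bounded. It is also
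closed: if the images of $\sigma^{(1)},\sigma^{(2)},\dots$ converge,
their limit is the image of $(\sigma_n^{(j(n))})_n$, where $j(n)$
tends to infinity slowly enough along $\mathcal U$. So $J$ is a
$\Zp[G_F]$-module.

By Lemma \ref{algebra} and Morita equivalence,
$J\otimes\Q=V_R\otimes_RY'$ for a submodule $Y'$ of $\Hom_R(Y,R)$. By
Lemma \ref{inflation}, no non-zero element of $Y$ vanishes on
$\Omega$. Since $R$ is self-injective, this forces $Y'=\Hom_R(Y,R)$.
Hence there is $\sigma\in\Omega$ whose image is $\frac t2B$, for some
integer $t\neq0$.

Choose generators of $Y$ coming from $H^1_Q(T_R)$, and represent them
modulo each $p^k$ by sequences of cocycles $y_{k,n}$. By the
Chebotarev theorem, there is a prime $q_n\notin S\cup Q_n$ with
Frobenius $c\,h^{p^n}\sigma_n$ on the finite extension of $K_{n^2}$
cut out by the $y_{k,n}$ with $k\leq n$. These primes form an
ultraprime $\q$.

Fix $k$. Some power $h^{p^a}$ acts trivially on $T_R/p^k$, so
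$y_{k,n}(h^{p^n})=0$ for $n\geq a+k$. If $g$ acts trivially on
$T_R/p^k$, any cocycle satisfies $y(cgcg)=(1+c)y(g)$. Therefore
$f_\q(y)=(1+c)\frac t2B(y)=tB(y)$ for $y\in Y$.
\end{dem}

\section{Choice of the auxiliary primes}\label{choice}

\subsection{A skew-Hermitian form}

Fix a finite set $Q$ of ultraprimes. In this subsection we suppose
that $\mathcal N=\Sel_Q(V_R)$ is free over $R$, of rank $r\leq d$.

A finite set $P$ disjoint from $Q$ is \textbf{adapted} if it has a
member $\q_1$ such that $f_{\q_1}$ is injective on $\mathcal N$, while
$f_\q(\mathcal N)=0$ for the other members. For such a set, put
$$
U_P=\Sel_Q^P(V_R)/\mathcal N,\qquad
A_P(x,y)=\sum_{\q\in P}e(f_\q x,s_\q y).
$$
By Lemma \ref{duality}, $U_P$ is free of rank $d\cdot\#P-r$ and $A_P$
is skew-Hermitian. It vanishes when $y\in\mathcal N$, so it is a form
on $U_P$.

Let $A$ and $A'$ be skew-Hermitian forms on a free module $U$ and on
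$V_R^-$, and let $B:U\rightarrow V_R^+$ be linear. We write $A[B,A']$
for the following skew-Hermitian form on $U\oplus V_R^-$:
$$
\big((x,a),(y,b)\big)\longmapsto
A(x,y)+e(Bx,b)-\overline{e(By,a)}+A'(a,b).
$$
Rescaling the second summand gives an isometry
\begin{equation}\label{scaling}
A[tB,t^2A']\simeq A[B,A'],\qquad t\in L^\times.
\end{equation}

\begin{lem}\label{form}
Let $P$ be adapted.
\begin{enumerate}
\item We have $\Sel_{Q\cup P}(V_R)\simeq\rad A_P$.
\item Let $\q$ be disjoint from $Q\cup P$, with $f_\q(\mathcal N)=0$.
Then $A_{P\cup\{\q\}}\simeq A_P[f_\q,A'_\q]$, for a form $A'_\q$ which
does not depend on $P$.
\end{enumerate}
\end{lem}

\begin{dem}
The module $\Sel_{Q\cup P}(V_R)$ maps to the radical, and the map is
injective because $f_{\q_1}$ is injective on $\mathcal N$. Conversely,
let $x$ represent an element of the radical. By Lemma
\ref{duality}(2), the vector $(f_\q x)_{\q\in P}$ lies in the double
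annihilator of the image of $\mathcal N$, which is that image. After
subtracting an element of $\mathcal N$, we get
$x\in\Sel_{Q\cup P}(V_R)$.

For (2), Lemma \ref{duality}(2) shows that $s_\q$ identifies
$\Sel_Q^{\{\q\}}(V_R)/\mathcal N$ with $V_R^-$, and that
$U_{P\cup\{\q\}}$ is the direct sum of $U_P$ and this module. On the
two summands the form is $A_P$ and $A'_\q(x,y)=e(f_\q x,s_\q y)$
respectively. For $x$ in the first summand and $y$ in the second, only
the term $e(f_\q x,s_\q y)$ remains.
\end{dem}

We cannot prescribe $A'_\q$. The next lemma shows that each of its
possible values can be compensated by a choice of $f_\q$.

\subsection{Linear algebra}

\begin{lem}\label{linear}
Let $A$ be a skew-Hermitian form on a free module $U$ of rank at least
$d$, and put $\delta=\dim\rad A_0$. For every $A'$ there is a map $B$
such that:
\begin{enumerate}
\item $\dim\rad\big(A[B,A']_0\big)\leq\max(\delta-d,1)$;
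\item if $\delta\leq d$, then $\dim\rad A[B,A']\leq1$.
\end{enumerate}
\end{lem}

\begin{dem}
Write $U=U_0\otimes_LR$. Restricting an alternating form to a
hyperplane which does not contain its radical lowers the dimension of
the radical by one. If the radical is zero, the restriction to any
hyperplane has a radical of dimension one. After $d$ steps we obtain
$U_1\subset U_0$ of codimension $d$ such that
$$
\dim\rad(A_0|_{U_1})\leq\max(\delta-d,1),
$$
and such that $U_1\cap\rad A_0=0$ if $\delta\leq d$.

Choose a surjection $B_0:U_0\rightarrow V^+$ with kernel $U_1$. The
radical of $A_0[B_0,0]$ projects isomorphically onto
$\rad(A_0|_{U_1})$. By semicontinuity, the radical of
$A_0[B_0,t^{-2}A'_0]$ is no larger for all but finitely many $t$. In
view of (\ref{scaling}), we obtain (1) on replacing $B_0$ by $tB_0$.
This also proves (2) if $R=L$, or if the radical of $A_0[B_0,A'_0]$ is
zero.

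It remains to treat the case where $R=L[\eps]$, $\delta\leq d$, and
this radical is spanned by a non-zero vector $z=(x,a)$. Both
components of $z$ are non-zero. Indeed, if $x=0$, then $a$ annihilates
$B_0U_0=V^+$, so $a=0$. If $a=0$, then $x\in U_1\cap\rad A_0=0$.

Take $B=B_0+\eps B_1$ with $B_1:U_0\rightarrow V^+$. Then
$$
A[B,A'](z,z)=A[B_0,A'](z,z)+2\eps\,e(B_1x,a),
$$
so we can choose $B_1$ to make this value non-zero. The value does not
change if the first argument is replaced by another lift of $z$. Hence
no lift of $z$ lies in the radical, which is therefore $L\eps z$.
\end{dem}

\subsection{The selection}

In Lemma \ref{linear} the map $B$ is chosen after $A'$, whereas
$A'_\q$ is only known once $\q$, and hence $f_\q$, has been chosen. We
get around this by preparing several sets $P$ at once, in such a way
that every value of $A'_\q$ suits one of them.

\begin{prop}\label{selection}
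Suppose that $\Sel_Q(V_R)$ is free of rank $r\leq d$, and let
$j\geq4$. There is a set $P$ of $j$ ultraprimes, disjoint from $Q$,
such that $\dim\Sel_{Q\cup P}(V_R)$ is at most $1$ and is congruent to
$jd-r$ modulo $2$.
\end{prop}

\begin{dem}
Consider the following conditions on a skew-Hermitian form $A$:
$$
(*_2)\ \dim\rad A_0\leq2d,\qquad(*_3)\ \dim\rad A_0\leq d,\qquad
(*_j)\ \dim\rad A\leq1\quad(j\geq4).
$$
We show by induction on $j\geq2$ that there is an adapted set $P$ with
$j$ members, disjoint from any given finite set, such that $A_P$
satisfies $(*_j)$. For $j=2$ the condition is automatic, and adapted
sets exist by Proposition \ref{chebotarev}.

Assume the assertion for $j$. Let $\mathfrak A$ be the finite
dimensional $L$-vector space of skew-Hermitian forms on $V_R^-$. For
$P$ as in the assertion and $B:U_P\rightarrow V_R^+$, put
$$
Z(P,B)=\{A'\in\mathfrak A:\ A_P[B,A']\textrm{ does not satisfy }
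(*_{j+1})\}.
$$
This set is defined by the vanishing of minors, so it is Zariski
closed. The rank of $U_P$ is $jd-r\geq d$. By Lemma \ref{linear}, for
any such $P$ and any $A'$ there is a map $B$ with $A'\notin Z(P,B)$.

We now choose disjoint sets $P_1,P_2,\dots$ as in the assertion, and
maps $B_1,B_2,\dots$. As long as $\bigcap_{i<k}Z(P_i,B_i)$ is not
empty, we pick a point in it and choose $B_k$ so that $Z(P_k,B_k)$
misses this point. The Zariski topology is Noetherian, so after
finitely many steps $\bigcap_iZ(P_i,B_i)=\emptyset$.

Let $Y=\sum_i\Sel_Q^{P_i}(V_R)$. Since the $P_i$ are disjoint, the
maps $s_\q$ show that $Y/\mathcal N=\bigoplus_iU_{P_i}$. By
Proposition \ref{chebotarev} there is a new ultraprime $\q$ such that
$f_\q$ is zero on $\mathcal N$ and equals $tB_i$ on every $U_{P_i}$,
with the same $t\neq0$. By (\ref{scaling}) we have
$Z(P_i,tB_i)=t^2Z(P_i,B_i)$, and these sets still have empty
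intersection. So $A'_\q$ lies outside one of them. By Lemma
\ref{form}(2), the corresponding adapted set $P_i\cup\{\q\}$ satisfies
$(*_{j+1})$. This completes the induction.

For $j\geq4$, Lemma \ref{form}(1) gives the bound. The radical of
$A_P$ is zero exactly when that of its reduction is zero. The latter
has dimension at most $1$, and has the parity of the rank $jd-r$.
\end{dem}

\begin{cor}\label{goodQ}
If $\dim\Sel(V)$ is odd, there is a non-empty set $Q$ of ultraprimes,
of even cardinality, such that $\dim\Sel_Q(V_\eps)=1$.
\end{cor}

\begin{dem}
Start with $Q=\emptyset$ and $R=L$. If $\dim\Sel_Q(V)>d$, choose $\q$
such that $f_\q:\Sel_Q(V)\rightarrow V^+$ is surjective. Lemma
\ref{duality}(2) gives $\Sel_Q^{\{\q\}}(V)=\Sel_Q(V)$, so adding $\q$
to $Q$ lowers the dimension by $d$. Repeat this until the dimension
$r=\dim\Sel(V)-d\cdot\#Q$ is at most $d$.

Next apply Proposition \ref{selection} with $R=L$ and with
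$j\in\{4,5\}$ congruent to $\#Q$ modulo $2$. Then $jd-r$ is odd. We
obtain a non-empty set $Q$ of even cardinality with
$\dim\Sel_Q(V)=1$.

By (\ref{epsseq}), either $\Sel_Q(V_\eps)$ has dimension $1$, or it is
free of rank $1$ over $L[\eps]$. In the second case apply Proposition
\ref{selection} once more, with $R=L[\eps]$ and $j=4$.
\end{dem}

\section{Proof of the main theorem}

\subsection{Return to finite level}

We no longer assume (\ref{full}). For a set $Q$ of ultraprimes, put
$\psi_n=\psi_{Q_n}:G_E\rightarrow\Z/p^{n^2}$.

\begin{thm}\label{tower}
Suppose that $V$ is absolutely irreducible and that $\dim\Sel(W)$ is
odd. For any choice of $S$ and $h$, there are a non-empty finite set
$Q$ of ultraprimes and an integer $k$ with the following property. For
almost all $n$, and for all $\zeta\in\mu_{p^{n^2}}\smallsetminus\{1\}$
outside at most $k$ conjugacy classes over $L$, the group
$H^1_f(E,W\otimes\zeta^{\psi_n})$ is a line of non-zero height.
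\end{thm}

\begin{dem}
Apply Corollary \ref{goodQ} to the representation $V'$ of Lemma
\ref{field}, and extend scalars to $L$. We get a non-empty set $Q$ of
even cardinality with $\dim\Sel_Q(V_\eps)=1$.

\emph{Modules of cocycles.} Put $\Lambda=\OO[[X]]$, with maximal ideal
$\m$, and $\Lambda_n=\Lambda/((1+X)^{p^{n^2}}-1)$. Let $G_E$ act on
$\Lambda_n$-modules by $(1+X)^{\psi_n}$. Put
$T_\eps=T_W[\eps]\subset W_\eps$. For $w\mid p$, let $Z_w$ be the free
$\OO$-module of finite rank formed by the cocycles
$G_{E_w}\rightarrow T_\eps$ whose class in $H^1(E_w,W_\eps)$ is
ordinary.

For a $\Lambda_n$-module $M$, let $\mathcal Z_n(M)$ be the module of
pairs $(x,(b_w))$, where
$$
x\in Z^1(G_{E,S\cup Q_n},T_\eps\otimes_\OO M),\qquad
b_w\in Z_w\otimes_\OO M,
$$
and $x|_{G_{E_w}}$ is the cocycle defined by $b_w$. This makes sense
because $\psi_n$ vanishes on $G_{E_w}$. The functor $\mathcal Z_n$ is
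left exact, so on finitely generated modules it is represented by the
Pontryagin dual $D_n$ of $\mathcal Z_n(\Lambda_n^\vee)$. The order of
$\mathcal Z_n(\Lambda/\m)$ is bounded, so the $D_n$ have a bounded
number of generators.

Let $D$ be the inverse limit over $i$ of the ultraproducts of the
modules $D_n/\m^i$. It is a finitely generated $\Lambda$-module, and
for each $i$ we have $D/\m^i\simeq D_n/\m^i$ for almost all $n$. An
element of $\Hom_\Lambda(D,M)$ is a compatible system, indexed by $i$,
of elements of the ultraproducts of the $\mathcal Z_n(M/\m^i)$.

\emph{The rank of $D$ is at most $2d+1$.} Let
$x\in\Hom_\Lambda(D,\Lambda)$ and $\q\in Q$. Fix $i$ and let $n$ be
large. By Lemma \ref{character}, $\phi_{q_n}^2$ acts trivially on
$T_\eps\otimes\Lambda/\m^i$, while $\tau_{q_n}$ acts by
$(1+X)^{\psi_n(\tau_{q_n})}$. Since $(\Nm q_n)^2\equiv1\bmod p^{n^2}$,
the tame relation gives, in the limit,
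$$
\big((1+X)^u-1\big)\,x(\phi_\q^2)=0\quad\textrm{in }
T_\eps\otimes\Lambda,
$$
where $u=\lim\psi_n(\tau_{q_n})\in\Zp^\times$. Hence $x(\phi_\q^2)=0$.

Now $\Hom_\Lambda(D,\Lambda)/X$ embeds in $\Hom_\Lambda(D,\Lambda/X)$,
and its $\OO$-rank is the rank of $D$. We have just seen that its
image consists of ordinary cocycles in $W_\eps$ which vanish at
$\phi_\q^2$ for all $\q\in Q$. The projection $V^+\rightarrow W$ is an
isomorphism, so by Shapiro's lemma their classes lie in the line
$\Sel_Q(V_\eps)$. The coboundaries form a space of dimension
$\dim W_\eps=2d$. This proves the bound.

\emph{Specialization.} It follows that $\Fitt_{2d+1}(D)\neq0$. Choose
$k$ such that this ideal is not contained in $\m^k$. Fitting ideals
commute with reduction modulo $\m^k$. So for almost all $n$, the ideal
$\Fitt_{2d+1}(D_n)$ of $\Lambda$ contains an element
$\Delta_n\notin\m^k$. The minimal polynomial of $\zeta-1$ over $L$
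lies in $\m$. Hence $\Delta_n(\zeta-1)=0$ for fewer than $k$ conjugacy
classes of $\zeta\in\mu_{p^{n^2}}$.

Let $\zeta\neq1$ lie outside these classes, and put
$\chi=\zeta^{\psi_n}$. Then $D_n\otimes_\Lambda L(\zeta)$ has
dimension at most $2d+1$ over $L(\zeta)$. Its dual is the space of
ordinary cocycles in $W_\eps\otimes\chi$, where the coboundaries have
dimension $2d$. So $\Sel(W_\eps\otimes\chi)$ has dimension at most $1$
over $L(\zeta)$. Since $\#Q$ is even, Lemma \ref{parity} shows that
$\Sel(W\otimes\chi)\neq0$. We conclude by Lemma \ref{criterion}.
\end{dem}

\subsection{End of the proof}\label{endproof}

Let $W$ be as in Theorem \ref{main}, and put the prescribed places in
$S$. Choose a set $Q_1$ of one or two Kolyvagin primes of depth $1$
such that $\dim\Sel(W)+d\cdot\#Q_1$ is odd. Let
$\chi_1=\zeta^{\psi_{Q_1}}$ with $\zeta$ of order $p$. By Lemma
\ref{parity}, the Selmer rank of $W_1=W\otimes\chi_1$ is odd.

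At a prime of $Q_1$, inertia acts on $W_1$ and on its conjugate by the
characters $\chi_1$ and $\chi_1^{-1}$. These are distinct, so
$\Ind W_1$ is absolutely irreducible. Apply Theorem \ref{tower} to
$W_1$ and $S\cup Q_1$. The set $\mu_{p^{n^2}}\smallsetminus\{1\}$ has
at least $n^2$ conjugacy classes. So we obtain at least $n^2-k$
characters $\chi_1\zeta^{\psi_n}$ with the required properties, for
arbitrarily large $n$. This proves Theorem \ref{main}.

\newpage

\centerline{\Large{Part II. Geometric part}}

\section{Heights of Heegner points}

\subsection{Shimura curves and CM points}

Let $f$ and $E$ be as in Theorem \ref{heegner}. Let $A/F$ be an
abelian variety attached to $f$, with an action of the ring of
integers $\OO_f$ of the Hecke field. Put
$W_f=V_pA\otimes_{\OO_f\otimes\Qp}L$, and let $\rho$ be the action of
$G_F$ on it. Since $f$ has no complex multiplication, the image of
every open subgroup of $G_F$ is Zariski dense in $\mathrm{GL}_2$. The
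ring class twists of $W_f$ satisfy (W1)--(W3).

Consider a Shimura curve with complex points
$$
B^\times\backslash\mathcal H^\pm\times\widehat B^\times/
\widehat F^\times U,
$$
where $E$ is embedded in the quaternion algebra $B$. Let $\pi$ be a
morphism from this curve to $A$ which kills the Hodge class, and let
$x=[z_0,b]$ be a CM point by $E$, defined over a ring class field $H$.
For a character $\chi$ of $\Gal(H/E)$, the associated \textbf{Heegner
point} is
$$
\sum_{\sigma\in\Gal(H/E)}\chi(\sigma)\,\sigma\pi(x)\ \in\
A(H)\otimes_{\OO_f}L(\chi).
$$
The Kummer map embeds it in $H^1_f(E,W_f\otimes\chi)$. For $\chi$ of
conductor prime to $N$, the sign of $L(s,f,\chi)$ is $-1$, and we use
the following known results.
\begin{itemize}
\item[(a)] Some Heegner point attached to $\chi$ is non-zero if and
only if $L'(1,f,\chi)\neq0$ \cite[Theorems 1.2 and 1.3]{YZZ}.
\item[(b)] In that case $H^1_f(E,W_f\otimes\chi)$ is a line
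\cite[Theorem 3.2]{Nek07}.
\item[(c)] For a prime $\mathfrak P\mid p$, there is a character
$\chi$ of $\mathfrak P$-power conductor with $L'(1,f,\chi)\neq0$
\cite[Theorem 1.5]{CV}.
\item[(d)] If the primes above $p$ split in $E$, then $L_p(\chi)=0$,
and the cyclotomic height pairing of Heegner points attached to $\chi$
and $\chi^{-1}$ is a multiple of $L'_{p,\xi_E}(\chi)$
\cite[Theorems A and B]{Dis17}.
\end{itemize}

\subsection{Non-vanishing in the auxiliary towers}

Let $\chi_0$ have conductor prime to $N$ and satisfy
$L'(1,f,\chi_0)\neq0$. Assume that $L$ contains its values, and put
$W=W_f\otimes\chi_0$. By (a), fix $\pi$ and $x=[z_0,b]$ whose Heegner
point $y_0$ for $\chi_0$ is non-zero, and let $H$ be the field of
definition of $x$ over $E$. Take $S$ so large that, for $v\notin S$,
the algebra $B_v$ is split and $b_vU_vb_v^{-1}$ is the unit group of a
maximal order containing $\OO_{E,v}$.

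We now choose the element $h$ in (\ref{frob}). As $E_\infty/E$ is
metabelian and contains $\mu_{p^\infty}$, the Lie algebra of
$\rho(G_{E_\infty})$ spans $\mathfrak{sl}_2(L)$. So there is
$h\in G_{E_\infty}$, trivial on $T/pT$, such that
$\tr(\rho(c)\log\rho(h))\neq0$. Since $\tr\rho(c)=0$, the number
$\tr\rho(c\,h^{p^n})$ has $p$-adic valuation $n+O(1)$. By
(\ref{frob}), every ultraprime $(q_n)$ then satisfies
\begin{equation}\label{aq}
v_p\big(a(q_n,f)\big)=n+O(1)\qquad(n\rightarrow\infty).
\end{equation}
This is small compared with the depth $n^2$.

Let $Q$ be a non-empty finite set of ultraprimes, and let $M_n$ be the
field cut out by $\psi_n$. It is totally ramified at the primes of
$Q_n$, where $H$ is unramified. Hence
$\Gal(HM_n/E)=\Gal(H/E)\times\Z/p^{n^2}$.

\begin{lem}\label{norm}
There is a point $y_n\in A(HM_n)$, which is a sum of images under
$\pi$ of Galois conjugates of one CM point, such that modulo torsion
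$$
\tr_{HM_n/H}(y_n)=\prod_{q\in Q_n}a(q,f)\cdot\pi(x).
$$
\end{lem}

The proof is in subsection \ref{normsection}.

\begin{prop}\label{survive}
There is a constant $C$ such that, for almost all $n$, we have
$L'(1,f,\chi_0\zeta^{\psi_n})\neq0$ for all
$\zeta\in\mu_{p^{n^2}}\smallsetminus\{1\}$ outside at most $Cn$
conjugacy classes over $L$.
\end{prop}

\begin{dem}
Let $\Gamma_n$ and $\Gamma$ be the quotients of
$A(HM_n)\otimes_{\OO_f}\OO$ and $A(H)\otimes_{\OO_f}\OO$ by their
torsion. The extension $HM_n/H$ is totally ramified at a prime of good
reduction which does not divide $p$. So
$A(HM_n)[p^\infty]=A(H)[p^\infty]$, and the order of this finite group
kills the torsion of $\Gamma_n/\Gamma$. In particular, the power of
$\varpi$ which divides $y_0$ in $\Gamma_n$ is bounded independently of
$n$.

Let $\gamma$ generate $\Gal(HM_n/H)$, and put
$$
\nu(Y)=\frac{Y^{p^{n^2}}-1}{Y-1},\qquad
y=\sum_{\sigma\in\Gal(H/E)}\chi_0(\sigma)\,\sigma y_n\in\Gamma_n.
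$$
The components of $y$ in the eigenspaces of $\gamma$ are multiples of
Heegner points attached to the characters $\chi_0\zeta^{\psi_n}$.
Suppose that they vanish for $j$ conjugacy classes of eigenvalues
$\neq1$. Let $g\in\OO[Y]$ be the product of the $j$ corresponding
monic irreducible factors of $\nu$. Then $y'=(\nu/g)(\gamma)\,y$ is
fixed by $\gamma$, and Lemma \ref{norm} gives
$$
\prod_{q\in Q_n}a(q,f)\cdot y_0=\nu(\gamma)\,y=g(1)\,y'\in
\varpi^j\Gamma_n.
$$
By (\ref{aq}) this implies $j=O(n)$. We conclude by (a).
\end{dem}

We can now prove Theorem \ref{heegner}. By (c), a character $\chi_0$
as above exists. Apply Proposition \ref{survive} to a single
ultraprime, and replace $\chi_0$ by one of the resulting characters
$\chi_0\zeta^{\psi_n}$. As in subsection \ref{endproof}, the
representation $\Ind(W_f\otimes\chi_0)$ is now absolutely irreducible.
By (a) and (b), its Selmer rank is $1$.

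Choose $\pi$, $x$, $S$ and $h$ for this new character $\chi_0$, and
let $Q$ and $k$ be given by Theorem \ref{tower}. For almost all $n$,
at least $n^2-k-Cn$ characters $\chi=\chi_0\zeta^{\psi_n}$ satisfy the
conclusions of both Theorem \ref{tower} and Proposition \ref{survive}.
For these characters, Heegner points span the lines
$H^1_f(E,W_f\otimes\chi^{\pm1})$, because
$L(s,f,\chi)=L(s,f,\chi^{-1})$. The height pairing between the two
lines is non-zero. This proves assertion 1, and assertion 2 follows
from (d).

\subsection{The norm relation}\label{normsection}

It remains to prove Lemma \ref{norm}. Put
$Z=\widehat E^\times\cap\widehat F^\times bUb^{-1}$. By Shimura's
reciprocity law, $\Gal(H/E)=\widehat E^\times/E^\times Z$.

Let $q\in Q_n$. The element $b_q$ defines a vertex of the Bruhat-Tits
tree of $\mathrm{PGL}_2(F_q)$. Since $q$ is inert and lies outside
$S$, the group $E_q^\times$ fixes this vertex and permutes its
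$\Nm q+1$ neighbours transitively. The stabilizer of a neighbour is
$F_q^\times(1+q\OO_{E,q})$.

Let $x'$ be the CM point obtained from $x$ by moving to a neighbour at
every $q\in Q_n$, and let $Z'\subset Z$ be the corresponding
stabilizer. Then
$$
\sum_{z\in Z/Z'}\rec(z)\,x'=\prod_{q\in Q_n}\mathrm T(q)\,x.
$$
View $\psi_n$ as a character of id\`eles. By Lemma \ref{character} it
vanishes on $E^\times Z'$, and it maps $Z$ onto $\Z/p^{n^2}$. Put
$$
y_n=\sum_{z\in Z/Z',\ \psi_n(z)=0}\pi\big(\rec(z)\,x'\big).
$$
This point is defined over $HM_n$, and its trace to $H$ is the image
under $\pi$ of the divisor above. Since $\pi$ kills the Hodge class,
we have $\pi\circ\mathrm T(q)=a(q,f)\,\pi$ modulo torsion. The lemma
follows.

\begin{thebibliography}{99}

\bibitem{AKS} T. Adachi, Y. Katagiri, R. Shii, \emph{A difference
formula of $p$-adic height pairings via the Bloch-Kato logarithm map},
arXiv:2609.35626.

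\bibitem{Ber} D. Bertrand, \emph{Valeurs de fonctions th\^eta et
hauteurs $p$-adiques}, S\'eminaire de th\'eorie des nombres, Paris
1980--81, Progr. Math. 22 (1982).

\bibitem{BD} A. Burungale, D. Disegni, \emph{On the non-vanishing of
$p$-adic heights on CM abelian varieties, and the arithmetic of Katz
$p$-adic $L$-functions}, Ann. Inst. Fourier 70 (2020).

\bibitem{CV} C. Cornut, V. Vatsal, \emph{Nontriviality of
Rankin-Selberg $L$-functions and CM points}, in $L$-functions and
Galois representations, London Math. Soc. Lecture Note Ser. 320
(2007).

\bibitem{Dis15} D. Disegni, \emph{$p$-adic heights of Heegner points
on Shimura curves}, Algebra Number Theory 9 (2015).

\bibitem{Dis17} D. Disegni, \emph{The $p$-adic Gross-Zagier formula on
Shimura curves}, Compos. Math. 153 (2017).

\bibitem{DL} D. Disegni, Y. Liu, \emph{A $p$-adic arithmetic inner
product formula}, Invent. Math. 236 (2024).

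\bibitem{Fla} M. Flach, \emph{A generalisation of the Cassels-Tate
pairing}, J. Reine Angew. Math. 412 (1990).

\bibitem{GZ} B. Gross, D. Zagier, \emph{Heegner points and derivatives
of $L$-series}, Invent. Math. 84 (1986).

\bibitem{How} B. Howard, \emph{The Iwasawa theoretic Gross-Zagier
theorem}, Compos. Math. 141 (2005).

\bibitem{KLR} C. Khare, M. Larsen, R. Ramakrishna, \emph{Constructing
semisimple $p$-adic Galois representations with prescribed
properties}, Amer. J. Math. 127 (2005).

\bibitem{Kob} S. Kobayashi, \emph{The $p$-adic Gross-Zagier formula
for elliptic curves at supersingular primes}, Invent. Math. 191
(2013).

\bibitem{KN} D. Kriz, A. Nordentoft, \emph{Horizontal $p$-adic
$L$-functions}, preprint (2023).

\bibitem{Ma} L. Ma, \emph{$p$-adic Gross-Zagier formula for Heegner
points on Shimura curves over totally real fields}, thesis (2014),
posted on arXiv in 2016.

\bibitem{MR02} B. Mazur, K. Rubin, \emph{Elliptic curves and class
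field theory}, Proceedings of the ICM, Beijing 2002, vol. II.

\bibitem{MR07} B. Mazur, K. Rubin, \emph{Finding large Selmer rank via
an arithmetic theory of local constants}, Ann. of Math. 166 (2007).

\bibitem{Nek93} J. Nekov\'a\v{r}, \emph{On $p$-adic height pairings},
S\'eminaire de th\'eorie des nombres, Paris 1990--91, Progr. Math. 108
(1993).

\bibitem{Nek95} J. Nekov\'a\v{r}, \emph{On the $p$-adic height of
Heegner cycles}, Math. Ann. 302 (1995).

\bibitem{Nek06} J. Nekov\'a\v{r}, \emph{Selmer complexes},
Ast\'erisque 310 (2006).

\bibitem{Nek07} J. Nekov\'a\v{r}, \emph{The Euler system method for CM
points on Shimura curves}, in $L$-functions and Galois
representations, London Math. Soc. Lecture Note Ser. 320 (2007).

\bibitem{Nek15} J. Nekov\'a\v{r}, \emph{Compatibility of arithmetic
and algebraic local constants (the case $\ell\neq p$)}, Compos. Math.
151 (2015).

\bibitem{PR} B. Perrin-Riou, \emph{Points de Heegner et d\'eriv\'ees
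de fonctions $L$ $p$-adiques}, Invent. Math. 89 (1987).

\bibitem{Sch} P. Schneider, \emph{$p$-adic height pairings II},
Invent. Math. 79 (1985).

\bibitem{Swe} N. Sweeting, \emph{Kolyvagin's conjecture and patched
Euler systems in anticyclotomic Iwasawa theory}, preprint (2020).

\bibitem{YZZ} X. Yuan, S. Zhang, W. Zhang, \emph{The Gross-Zagier
formula on Shimura curves}, Ann. of Math. Studies 184 (2013).

\bibitem{Zhang} S. Zhang, \emph{Heights of Heegner points on Shimura
curves}, Ann. of Math. 153 (2001).

\end{thebibliography}

\end{document}
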